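\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}

\title{Occupation times for long-range asymmetric exclusion:\\
the KPZ exponent for every index $\alpha>3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the occupation time of a site, for one-dimensional asymmetric exclusion at density $1/2$ with jump rates of order $|z|^{-1-\alpha}$, has variance of order $t^{4/3}$ for every $\alpha>3/2$. This settles a conjecture of Bernardin, Gon\c calves and Sethuraman, and shows that the variance exponent crosses over at $\alpha=3/2$, well inside the range in which the jumps have infinite variance. The bounds hold at every time $t\ge1$ and contain no logarithmic factors. The proof rests on a fractional smoothness estimate for the totally asymmetric nearest-neighbor process: moving one particle of the initial configuration a distance $z$ changes the expected occupation of a site by an amount that grows in $L^2$ at most like $z^{3/4}$.
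\end{abstract}

\section{Introduction and the main result}

Let $p$ be a probability distribution on $\Z\setminus\{0\}$. In the exclusion process $\eta_t\in\{0,1\}^\Z$ with jump law $p$, each particle attempts a jump of size $z$ at rate $p(z)$, and the attempt fails if the target site is occupied. The generator is
\[
L=\sum_{z\ne0}p(z)L_z,\qquad
L_zf(\eta)=\sum_{x\in\Z}\eta(x)\big(1-\eta(x+z)\big)\nabla_{x,x+z}f(\eta),
\]
where $\nabla_{x,y}f(\eta)$ is the change in $f$ when $\eta(x)$ and $\eta(y)$ are exchanged. We start the process from the Bernoulli product measure $\nu$ of density $1/2$, which is invariant, and study the variance of the occupation time of the origin,
\[
\sigma_t^2=\E\bigg[\Big(\int_0^t\big(\eta_s(0)-\tfrac12\big)\,ds\Big)^2\bigg].
\]
If $Q_s$ is the position of a second-class particle started at the origin, then (see \cite[Section~1.1]{BGS})
\begin{equation}\label{eq:ell}
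\sigma_t^2=\frac12\int_0^t\ell(s)\,ds,\qquad \ell(t)=\int_0^t\P(Q_s=0)\,ds.
\end{equation}

Suppose that the drift $m=\sum_zzp(z)$ is nonzero. The density $1/2$ is then the only one at which the second-class particle has zero velocity. For finite-range $p$, the Kardar--Parisi--Zhang (KPZ) prediction is that $Q_t$ spreads over a distance $t^{2/3}$ \cite{BKS}; see \cite{FS,BS,QV} for rigorous forms of this statement. It suggests $\sigma_t^2\asymp t^{4/3}$, where $\asymp$ means that the ratio of the two sides stays between two positive constants. The bounds in the literature are $t^{5/4}$ from below, in the sense of Laplace transforms \cite{B}, and $t^{3/2}$ from above. A recent account is given in the introduction of \cite{GYZ}.

Bernardin, Gon\c calves and Sethuraman \cite{BGS} considered the long-range laws $p(\pm z)=c_\pm z^{-1-\alpha}$, $z\ge1$, with $c_+\ne c_-$. For $\hat\sigma(\lambda)=\int_0^\infty e^{-\lambda t}\sigma_t^2\,dt$ and small $\lambda$, they proved \cite[Theorem~2.14]{BGS}
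\begin{equation}\label{eq:BGS}
\begin{aligned}
&\hat\sigma(\lambda)\asymp\lambda^{-3+1/\alpha}&&(1<\alpha\le\tfrac32),\\
&c\lambda^{-2-1/(2\alpha)}\le\hat\sigma(\lambda)\le C\lambda^{-3+1/\alpha}\qquad&&(\tfrac32<\alpha<2).
\end{aligned}
\end{equation}
The first line corresponds to $\sigma_t^2\asymp t^{2-1/\alpha}$, which reaches the KPZ value at $\alpha=3/2$. They conjectured that the exponent stays there, that is, $\hat\sigma(\lambda)\asymp\lambda^{-7/3}$ for all $\alpha\ge3/2$ \cite[Conjecture~2.17]{BGS}.

For $\alpha>2$, they reduced the conjecture to the finite-range case \cite[Theorem~2.4]{BGS}, by a comparison of resolvents of the kind introduced by Sethuraman \cite{S} and used by Quastel and Valk\'o \cite{QV}. That comparison needs the two Dirichlet forms to be equivalent. They are not equivalent when $\alpha\le2$, so for $3/2<\alpha\le2$ the method gives no answer even if the nearest-neighbor variance is known exactly. In this paper we prove the conjecture in its whole range.

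\begin{theorem}\label{thm:main}
Suppose that $m\ne0$ and that one of the following holds:
\begin{itemize}
\item[(a)] $p(z)+p(-z)\asymp z^{-1-\alpha}$ for large $z$, with $\alpha>3/2$;
\item[(b)] the support of $p$ generates the group $\Z$, and $\sum_z|z|^{7/4}p(z)<\infty$.
\end{itemize}
Then, for all $t\ge1$,
\[
\sigma_t^2\asymp t^{4/3},\qquad\int_0^t\P(Q_s=0)\,ds\asymp t^{1/3}.
\]
\end{theorem}

Together with \eqref{eq:BGS}, this identifies the variance exponent of the models in \cite{BGS} as $2-1/(\alpha\wedge\frac32)$ for every $\alpha>1$. For symmetric jumps the exponent is $2-1/(\alpha\wedge2)$ \cite{BGS}, as for independent random walks. The shift of the crossover from $2$ to $3/2$ is therefore a joint effect of the drift and the exclusion rule.

For the models in \cite{BGS}, the conclusion extends to $\int_0^tf(\eta_s)\,ds$ for any mean-zero local function $f$ of degree one in the sense of that paper. Indeed, such an $f$ is a nonzero multiple of $\eta(0)-\frac12$ plus a function whose time integral has variance $O(t\log t)$ \cite[Section~2]{BGS}.

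We also compare $L$ with the generator $L_1$ of the totally asymmetric simple exclusion process (TASEP), but we do so only on one function, the solution of the TASEP resolvent equation. For a general function, exchanges at distance $z$ can cost $z^2$ times as much Dirichlet energy as nearest-neighbor exchanges. We show that for this function the factor is at most of order $z^{3/2}$, which is summable against $z^{-1-\alpha}$ precisely when $\alpha>3/2$.

Section~\ref{s:known} collects the known results that we use. In Section~\ref{s:thm}, we state the $z^{3/2}$ estimate as a key proposition and deduce Theorem~\ref{thm:main} from it. The proposition is proved in Section~\ref{s:prop} by resampling the height function of a TASEP with one second-class particle.

\section{Summary of the relevant known results}\label{s:known}

We begin with notation. The inner product and norm of $L^2(\nu)$ are $(\cdot,\cdot)$ and $\|\cdot\|$. The $L^q$ norm of a random variable is $\|\cdot\|_q$. Intervals are intervals of integers, a \emph{dyadic} number is one of $1,2,4,\dots$, and $C,c$ are positive constants that may change from line to line and never depend on $t$. Let
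\[
\cD_z(f)=\sum_x\|\nabla_{x,x+z}f\|^2,\qquad \cE(f)=\frac14\sum_zp(z)\cD_z(f).
\]
Let $D_xf(\eta)$ be the value of $f$ with $\eta(x)$ set to $1$ minus its value with $\eta(x)$ set to $0$. Let $\cC$ be the class of continuous $f$ with $\sum_x\|D_xf\|_\infty<\infty$.

The following facts are in \cite[Chapters~I, IV.4 and VIII]{L}. The class $\cC$ lies in the domain of $L$. The adjoint $L^*$ is the exclusion generator with jump law $p(-\,\cdot)$, and local functions form a core for it. Since $-(f,L^*f)=\cE(f)$ for local $f$, Fatou's lemma gives
\begin{equation}\label{eq:form}
\cE(f)\le-(f,L^*f)\qquad\text{for all $f$ in the domain of $L^*$.}
\end{equation}
Set
\[
w(\eta)=\eta(0)-\tfrac12,\qquad\phi_t=e^{tL_1}w.
\]
Then $\sum_x\|D_x\phi_t\|_\infty\le e^{Ct}$. By the basic coupling, $D_x\phi_t(\eta)$ is the probability that a TASEP second-class particle, started at $x$ in the configuration $\eta$, is at the origin at time $t$. Hence, by translation invariance,
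\begin{equation}\label{eq:mass}
0\le D_x\phi_t\le1,\qquad\sum_x\E_\nu[D_x\phi_t]=1,\qquad\big(\eta(x)-\tfrac12,\phi_t\big)=\tfrac14\E_\nu[D_x\phi_t].
\end{equation}

A \emph{height function} of $\eta$ is a function $h$ on $\Z$ with $h(x)-h(x-1)=1-2\eta(x)$. Under $\nu$ it is a two-sided simple random walk. The TASEP is driven by independent rate-one Poisson clocks. A ring at $x$ replaces $h(x)$ by $\min\{h(x-1),h(x+1)\}+1$, so it raises a local minimum by $2$ and otherwise does nothing. For a given $t$, let $H^y$, $y\in\Z$, be the height functions at time $t$ started from the wedges $|\cdot-y|$ and run with common clocks.

Finally, let $B_0,B_1,B_2$ be independent simple random walks started at $0$. For $s\ge0$, let $\tau_s$ be the first time at which $B_0+B_1$ or $B_0+B_2$ is smaller than $-s$.

\begin{proposition}\label{prp:known}
\begin{itemize}
\item[(i)] The TASEP height function at time $t$ started from $h$ has the law of
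\begin{equation}\label{eq:var}
y\mapsto\min_x\{h(x)+H^y(x)\}.
\end{equation}
\item[(ii)] For $q\ge1$, $t\ge1$ and $|x|\le3t/4$,
\begin{equation}\label{eq:onept}
\Big\|H^0(x)-\frac t2-\frac{x^2}{2t}\Big\|_q\le C_qt^{1/3}.
\end{equation}
\item[(iii)] $\P(\tau_0>n)\asymp n^{-3/4}$ for $n\ge1$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) is the envelope property \cite{Se} combined with time reversal. A ring at $x_0$ acts on height functions as the min-plus matrix $|x-y|+2\cdot\one\{x=y=x_0\}$. This matrix is symmetric, so the column $y$ of a product of such matrices is obtained by applying the rings to $|\cdot-y|$ in the opposite order. Almost surely, only finitely many rings matter for each $y$.

For (ii), $\P(H^0(x)\ge|x|+2n)=\P(\lambda_{n+|x|,n}\le t)$. Here $\lambda_{k,n}$ is the largest eigenvalue of $ZZ^*$ for an $n\times k$ matrix $Z$ of standard complex Gaussians \cite[Proposition~1.4]{J}. By \cite[Theorem~2]{LR}, for $k\ge n$ and $0<\delta\le1$,
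\[
\P\big(\big|\lambda_{k,n}(\sqrt k+\sqrt n)^{-2}-1\big|\ge\delta\big)\le Ce^{-cn\delta^{3/2}}.
\]
The function $n\mapsto(\sqrt{n+|x|}+\sqrt n)^2$ has slope at least $4$. It equals $t$ at $n_0=(t-|x|)^2/(4t)\ge t/64$, and $|x|+2n_0=t/2+x^2/(2t)$. Use the tail bound for $n\ge n_0/2$, and monotonicity in $n$ for smaller $n$. This shows that the variable in \eqref{eq:onept} exceeds $st^{1/3}$ in absolute value with probability at most $Ce^{-cs}$.

Part (iii) is a case of \cite[Theorem~1]{DW}; see the example that follows it there. A centered planar walk with bounded steps of correlation $\varrho$, started at a point of the quadrant from which it can move arbitrarily deep inside, stays in the quadrant for $n$ steps with probability of order $n^{-\pi/(2\arccos(-\varrho))}$. In our case $\varrho=1/2$.
\end{proof}

We will also use the FKG inequality \cite{FKG} in the following form. A \emph{bridge} is a path with steps $\pm1$ and prescribed values at the two ends of an interval. Bridges, and also pairs of bridges, form a finite distributive lattice under the pointwise order. Therefore, reweighting their uniform distribution by a nonincreasing function can only decrease the expectation of a nondecreasing function.

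\section{Proof of Theorem~\ref{thm:main} subject to a key proposition}\label{s:thm}

For $t\ge64$, let $R=R(t)$ be the dyadic number with $R\le t^{2/3}<2R$, and write
\[
\jb x=1+|x|/R.
\]

\begin{proposition}\label{prp:key}
For all $t\ge64$, $a\in\Z$ and $1\le z\le R$,
\begin{align}
\|D_a\phi_t\|&\le\frac CR\,\jb a^{-3},\label{eq:key1}\\
\|\nabla_{a,a+z}\phi_t\|&\le\frac CR\Big(\frac zR\Big)^{3/4}\jb a^{-3}.\label{eq:key2}
\end{align}
\end{proposition}

The next lemma converts this information on the TASEP into information on $L$. Its proof uses the decomposition into cycles that underlies Varadhan's sector condition \cite{V}.

\begin{lemma}\label{lmm:sector}
Assume (a) or (b). Let $f\in\cC$ satisfy $\cD_z(f)\le\Xi z^{3/2}$ for all $z\ge1$. Then, for every $g\in L^2(\nu)$ with $\cE(g)<\infty$,
\[
\big|\big(g,(L-mL_1)f\big)\big|\le C\sqrt{\Xi\,\cE(g)}.
\]
\end{lemma}

\begin{proof}
A transposition at distance $y+y'$ is a product of two at distance $y$ and one at distance $y'$. Since $\nu$ is exchangeable, for integers $y,y'$ of either sign,
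\begin{equation}\label{eq:tri}
\cD_{y+y'}(g)^{1/2}\le2\cD_y(g)^{1/2}+\cD_{y'}(g)^{1/2}.
\end{equation}
In case (a), let $n$ be large and $1\le z\le n$. Writing $z=(z+y)-y$ and averaging over $n<y\le2n$ gives $\cD_z(g)\le Cn^{-1}\sum_{n<y\le3n}\cD_y(g)\le Cn^\alpha\cE(g)$. In case (b), \eqref{eq:tri} gives $\cD_z(g)\le4z^2\cD_1(g)\le Cz^2\cE(g)$. Put $\beta=\alpha$ in case (a) and $\beta=2$ in case (b), and let $\gamma=\frac\beta2+\frac34>1$. In both cases,
\begin{equation}\label{eq:beta}
\cD_z(g)\le Cz^\beta\cE(g)\quad(z\ge1),\qquad\sum_z|z|^\gamma p(z)<\infty.
\end{equation}
In case (a), the second statement is equivalent to $\alpha>3/2$.

Since $(g,(L_z+L_{-z})f)=-\frac12\sum_x(\nabla_{x,x+z}g,\nabla_{x,x+z}f)$, the Schwarz inequality yields
\begin{equation}\label{eq:2cycle}
\big|\big(g,(L_z+L_{-z})f\big)\big|\le Cz^\gamma\sqrt{\Xi\,\cE(g)}\qquad(z\ge1).
\end{equation}
Next let $z=y+y'$ with $y,y'\ge1$. Then $L_y+L_{y'}+L_{-z}=\sum_xT_x$, where $T_x$ is the exclusion generator on the directed triangle $x\to x+y\to x+z\to x$. If the triangle holds one or two particles, exactly one jump is possible. Thus $T_xf=f\circ\vartheta_x-f$, where $\vartheta_x$ cyclically permutes the arrangements of a given number of particles on the triangle, and so preserves $\nu$.

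Let $\bar f$ be the average of $f$ over these arrangements. Then $|(g,T_xf)|\le2\|g-\bar g\|\,\|f-\bar f\|$. Any two arrangements differ by one exchange, so
\[
\|f-\bar f\|\le\|\nabla_{x,x+y}f\|+\|\nabla_{x+y,x+z}f\|+\|\nabla_{x,x+z}f\|,
\]
and likewise for $g$. Summing over $x$ and subtracting the term in \eqref{eq:2cycle}, we get
\[
\big|\big(g,(L_z-L_y-L_{y'})f\big)\big|\le Cz^\gamma\sqrt{\Xi\,\cE(g)}.
\]

Let $e_i=\max_{1\le z\le2^i}|(g,(L_z-zL_1)f)|$. Then $e_0=0$, and the choice $y=\lfloor z/2\rfloor$ gives $e_i\le2e_{i-1}+C2^{i\gamma}\sqrt{\Xi\,\cE(g)}$. Since $\gamma>1$, it follows that
\[
\big|\big(g,(L_z-zL_1)f\big)\big|\le C|z|^\gamma\sqrt{\Xi\,\cE(g)}
\]
for $z\ge1$. By \eqref{eq:2cycle}, the same holds for $z\le-1$. Now multiply by $p(z)$ and sum, using \eqref{eq:beta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} subject to Proposition~\ref{prp:key}]
Reflecting space and multiplying all rates by a constant, we may assume $m=1$. Throughout, $\lambda>0$ is small. Let
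\[
V(\lambda)=\big(w,(\lambda-L)^{-1}w\big),\qquad V_1(\lambda)=\big(w,(\lambda-L_1)^{-1}w\big).
\]

\smallskip
(i) First we show that $V_1(\lambda)\asymp\lambda^{-1/3}$. Let $U(x)=\int_0^\infty e^{-\lambda t}\E_\nu[D_x\phi_t]\,dt$. By \eqref{eq:mass}, $V_1=U(0)/4$ and $\sum_xU(x)=1/\lambda$. The upper bound follows from \eqref{eq:key1}. The same estimate gives
\[
\sum_{|x|>n}U(x)\le64+C\lambda^{-5/3}/n\le1/(2\lambda)
\]
when $n$ is a large multiple of $\lambda^{-2/3}$. The inequality $(f,(\lambda-L_1)^{-1}f)\ge0$, applied to $f=\eta(x)-\eta(0)$, reads $U(x)+U(-x)\le2U(0)$. Hence $(2n+1)U(0)\ge1/(2\lambda)$, which is the lower bound.

\smallskip
(ii) Next we show that $V(\lambda)\asymp\lambda^{-1/3}$. We have
\begin{equation}\label{eq:Dz}
\cD_z(\phi_t)\le Cz^{3/2}t^{-5/3}\qquad(z\ge1,\ t>0).
\end{equation}
For $t\ge64$ and $z\le R$, this is \eqref{eq:key2} squared and summed over $a$. In the remaining cases use $\cD_z(\phi_t)\le4\sum_x\|D_x\phi_t\|^2$. The right side is at most $C/R$ for $t\ge64$ by \eqref{eq:key1}, and at most $4$ for all $t$ by \eqref{eq:mass}.

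Let $u_T=\int_0^Te^{-\lambda t}\phi_t\,dt\in\cC$. By \eqref{eq:Dz} and the Minkowski inequality,
\[
\cD_z(u_T)\le Cz^{3/2}\Big(\int_0^\infty e^{-\lambda t}t^{-5/6}\,dt\Big)^2\le Cz^{3/2}\lambda^{-1/3}.
\]
Let $v=(\lambda-L^*)^{-1}w$. By \eqref{eq:form}, $\cE(v)\le(v,w)=V(\lambda)$. Moreover,
\[
(w,u_T)=\big(v,(\lambda-L)u_T\big)=\big(v,w-e^{-\lambda T}\phi_T\big)-\big(v,(L-L_1)u_T\big).
\]
Applying Lemma~\ref{lmm:sector} and letting $T\to\infty$, we obtain
\[
|V(\lambda)-V_1(\lambda)|\le C\lambda^{-1/6}\sqrt{V(\lambda)}.
\]
In view of (i), this keeps $\lambda^{1/3}V(\lambda)$ away from both $0$ and $\infty$.

\smallskip
(iii) Finally we remove the Laplace transform. By stationarity, $\hat\sigma(\lambda)=2\lambda^{-2}V(\lambda)\asymp\lambda^{-7/3}$ and $\sigma_{s+s'}\le\sigma_s+\sigma_{s'}$. Averaging $\sigma_t^2\le2\sigma_s^2+2\sigma_{t-s}^2$ over $s\in[0,t]$ gives, for large $t$,
\[
\sigma_t^2\le\frac4t\int_0^t\sigma_s^2\,ds\le\frac{4e}t\,\hat\sigma(1/t)\le Ct^{4/3}.
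\]
Since $\sigma_t\le t/2$, the bound holds for all $t$. Subadditivity now gives $\sigma_s\le(s/t)\sigma_t+Ct^{2/3}$ for all $s,t>0$. Taking $\lambda=\delta/t$ with $t\ge1$ and $\delta$ small, we get
\[
c\,\delta^{-7/3}t^{7/3}\le\hat\sigma(\delta/t)\le4\delta^{-3}t\,\sigma_t^2+C\delta^{-1}t^{7/3}.
\]
For a small fixed $\delta$ the last term is at most half of the left side, and so $\sigma_t^2\ge ct^{4/3}$. The function $\ell$ in \eqref{eq:ell} is nondecreasing, whence $2\sigma_t^2/t\le\ell(t)\le2\sigma_{2t}^2/t$. This proves both claims.
\end{proof}

We end the section with an informal explanation of the exponent $3/4$ in \eqref{eq:key2}. Moving a particle from $a$ to $a+z$ raises $h$ on an interval $I$ of length $z$. By \eqref{eq:var}, this can affect $\eta_t(0)$ only if the minimum is attained in $I$. The square of the probability of this event involves two independent copies of the dynamics and a single $h$. Locally the three height functions resemble independent random walks, so on each side of $I$ we meet the event in Proposition~\ref{prp:known}(iii). Each side costs $(z/R)^{3/4}$, and the $L^2$ norm is the square root of the product.

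The factor $1/R$ appears because $\eta_t(0)$ is a difference of two neighboring heights. The unique discrepancy between the slopes of $H^0$ and $H^{-1}$ must lie within distance of order $R$ of the origin, which costs $R^{-1/2}$. In addition, the minima on its two sides must nearly coincide, which costs another $R^{-1/2}$. The task is to show that these costs multiply with no loss.

\section{Proof of Proposition~\ref{prp:key}}\label{s:prop}

In Section~\ref{ss:exact}, we bound the gradients of $\phi_t$ by probabilities of near ties and prove a monotonicity property of the joint law of $H^0$ and $H^{-1}$. Section~\ref{ss:reg} controls the fluctuations of these functions. In Section~\ref{ss:resample}, we use the monotonicity to bound near ties by a random-walk quantity, which is estimated in Section~\ref{ss:rw}. The pieces are assembled in Section~\ref{ss:end}. Resampling arguments of this type are familiar from Gibbsian line ensembles \cite{CH,CD}, but we prove directly everything that we need. Throughout, $t\ge64$.

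\subsection{The marked height function}\label{ss:exact}

The configurations of $H^0$ and $H^{-1}$ differ at one site $\xi=\xi_t$. This is the position of a second-class particle that starts at the origin, with all negative sites occupied and all positive sites empty. The difference $H^0-H^{-1}$ equals $1$ on $(-\infty,\xi-1]$ and $-1$ on $[\xi,\infty)$. We call
\[
H=\tfrac12(H^0+H^{-1})
\]
the \emph{marked path}. Its steps are $\pm1$, except for a flat step between $\xi-1$ and $\xi$.

A \emph{wedge path} is a path with steps $\pm1$ that equals $|x|$ for large $|x|$. We identify it with its configuration, a word in the letters $1$ and $0$ that begins with infinitely many $1$'s and ends with infinitely many $0$'s. The word, taken up to translation, determines the path. In the same way, a marked path is identified with a word $\su2\sv$, where $2$ stands for the second-class particle. Let $\pi_t$ be the law of $H^0$ and $\mu_t$ the law of $H$.

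For $H=\su2\sv$, let $\hat H$ be the wedge path $\su10\sv$. It has a local minimum at $\xi$, and
\begin{equation}\label{eq:hat}
\hat H(x)=\begin{cases}H(x)+\frac12&(x<\xi),\\ H(\xi)-\frac12&(x=\xi),\\ H(x-1)+\frac12&(x>\xi).\end{cases}
\end{equation}
The path $\su01\sv$ is $\hat H+2\cdot\one_{\{\xi\}}$.

The first identity below is elementary and may well be known. The second is a time-dependent form of the representation of a second-class particle as a commutator in the matrix ansatz of Derrida, Janowsky, Lebowitz and Speer \cite{DJLS}.

\begin{lemma}\label{lmm:exact}
For every wedge path $G$ and every marked path $\su2\sv$,
\begin{align}
\pi_t(G)&=e^{-t}\,\P(H^0\ge G),\label{eq:pi}\\
\mu_t(\su2\sv)&=\pi_t(\su10\sv)-\pi_t(\su01\sv).\label{eq:mu}
\end{align}
Consequently $\pi_t$ is nonincreasing for the pointwise order. So is $\mu_t$, on each set of marked paths with given values of $\xi$ and $H(\xi)$.
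\end{lemma}

\begin{proof}
Both chains only move upward in a graded state space in which each state has finitely many predecessors. Their forward equations therefore have unique solutions, by induction on the grade.

A wedge path has exactly one more local minimum than it has local maxima. Hence the forward equation can be written as
\[
\frac d{dt}\,e^t\pi_t(G)=\sum_{j:\ \text{local max.\ of }G}\big(e^t\pi_t(G-2\cdot\one_{\{j\}})-e^t\pi_t(G)\big).
\]
This is the backward equation of the chain that lowers each local maximum at rate one. So $e^t\pi_t(G)$ is the probability that this chain, started at $G$, has reached $|\cdot|$ by time $t$. Attach independent exponential waiting times to the boxes of the Young diagram between $|\cdot|$ and $G$. The time needed to remove all the boxes is the largest sum of waiting times along a chain of boxes, and so is the time needed to add them all. This proves \eqref{eq:pi}.

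Let $\tilde\mu_t(\su2\sv)$ be the right side of \eqref{eq:mu}. It agrees with $\mu_t$ at $t=0$. In either forward equation, a bond with letters $10$, $12$ or $20$ contributes minus the probability of the word. A bond with letters $01$, $21$ or $02$ contributes the probability of the word with these two letters exchanged.

Differentiate $\tilde\mu_t(\su2\sv)$. The bonds inside $\su$ or inside $\sv$ give the required terms by linearity. The central bonds of $\su10\sv$ and $\su01\sv$ together give $-2\pi_t(\su10\sv)$. Add one half of this to the contribution of each adjacent bond. The results are
\begin{align*}
\su=\su'1:&\quad\pi_t(\su'101\sv)-\pi_t(\su'110\sv)=-\tilde\mu_t(\su'12\sv),\\
\su=\su'0:&\quad\pi_t(\su'100\sv)-\pi_t(\su'010\sv)=\tilde\mu_t(\su'20\sv),\\
\sv=0\sv':&\quad\pi_t(\su010\sv')-\pi_t(\su100\sv')=-\tilde\mu_t(\su20\sv'),\\
\sv=1\sv':&\quad\pi_t(\su110\sv')-\pi_t(\su101\sv')=\tilde\mu_t(\su12\sv').
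\end{align*}
These are the required terms for the two bonds next to the letter $2$, which proves \eqref{eq:mu}.

Finally, a marked path with $\xi=j$ and $\hat H=G$ has probability $e^{-t}\P(H^0\ge G,\ H^0(j)=G(j))$, by \eqref{eq:pi} and \eqref{eq:mu}. Together with \eqref{eq:hat}, this gives the monotonicity of $\mu_t$.
\end{proof}

Define
\[
\psi(x)=\frac18\min\Big\{\frac{x^2}{R^2},\frac{|x|}{\sqrt R}\Big\},
\]
so that $\psi(x)\ge|x|/(8R)$ for $|x|\ge R$. For a height function $h$, let $\Gamma(h)$ be the least integer $\Gamma\ge1$ such that
\begin{equation}\label{eq:Gamma}
h(o)-h(x)\le\tfrac12\sqrt R\,\psi(x)\qquad\text{whenever }|o|\le R\text{ and }|x|\ge\Gamma R.
\end{equation}
We only consider $h$ with $\Gamma(h)<\infty$, which holds $\nu$-almost surely. Then $S=h+H$ tends to $+\infty$ in both directions. Let $x_-$ be the leftmost minimizer of $S$ on $(-\infty,\xi-1]$, and $x_+$ the rightmost minimizer on $[\xi,\infty)$. The event of a \emph{near tie} is
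\[
\cT=\{|S(x_-)-S(x_+)|\le1\}.
\]
Probabilities of such events are taken over $H$ with $h$ fixed, and are functions of $h$.

\begin{lemma}\label{lmm:tie}
Let $h$ be a height function of $\eta$, and let $\eta(a)=1$. Then
\begin{equation}\label{eq:tie1}
D_a\phi_t(\eta)\le\P(\cT,\ x_-<a\le x_+).
\end{equation}
If also $b>a$ and $\eta(b)=0$, then
\begin{equation}\label{eq:tie2}
|\nabla_{a,b}\phi_t(\eta)|\le\P\big(\cT,\text{ exactly one of }x_-,x_+\text{ lies in }[a,b-1]\big).
\end{equation}
\end{lemma}

\begin{proof}
All steps of $S$ are even, except the one between $\xi-1$ and $\xi$, which is odd. So $S(x_-)-S(x_+)$ is odd. In the representation \eqref{eq:var}, the heights at $0$ and at $-1$ are
\[
\min\{S(x_-)+\tfrac12,\ S(x_+)-\tfrac12\}\quad\text{and}\quad\min\{S(x_-)-\tfrac12,\ S(x_+)+\tfrac12\},
\]
respectively. Hence $\phi_t(\eta)+\frac12=\P(S(x_+)<S(x_-))$.

The two modifications of $\eta$ raise $h$ by $2$ on $I=[a,\infty)$ and on $I=[a,b-1]$, respectively. Each one-sided minimum then increases by $0$ or $2$. Their order changes only if they differ by $1$, the smaller one increases and the larger one does not. In that case all minimizers on one side of $\xi$ lie in $I$, and some minimizer on the other side lies outside $I$. Since $I$ is an interval, the outermost minimizer on that other side lies outside $I$ too.
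\end{proof}

\subsection{Fluctuation bounds}\label{ss:reg}

Let $G$ be a wedge path or a marked path, let $F\subset\Z$, and let $r\le R$ be dyadic. Define $K_r(G;F)$ as the maximum of $1$ and of all the following quantities with $x,y\in F$:
\begin{gather}
\frac{|G(x)-G(y)|}{\sqrt s\,\jb x^2}\qquad\big(s\in\{r,R\},\ |x-y|\le s\big),\label{eq:K1}\\
\psi(x)-\frac{G(x)-t/2}{\sqrt R},\qquad\frac{G(x)-t/2}{\sqrt R}-\jb x^2.\label{eq:K2}
\end{gather}
The maximum is attained, because $G(x)-|x|$ is bounded. We write $K_r(G)=K_r(G;\Z)$. The point of the next lemma is that it retains the factor $R^{-1/2}$, the cost of finding $\xi$ near the origin.

\begin{lemma}\label{lmm:reg}
For $q\ge1$, $M\ge1$ and dyadic $r\le R$,
\begin{equation}\label{eq:reg}
\E\big[K_r(H)^q;\ \jb\xi\le M\big]\le C_q\,MR^{-1/2}(R/r)^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $q\ge4$ and that $M$ is an integer. First we prove
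\begin{equation}\label{eq:reg0}
\E[K_r(H^0)^q]\le C_qR/r.
\end{equation}
We claim that
\begin{equation}\label{eq:incr}
\|H^0(x+n)-H^0(x)\|_q\le C_q\jb x\sqrt n\qquad(x\in\Z,\ 1\le n\le R).
\end{equation}
For $n=R$ and $|x|\le t/2$, this follows from \eqref{eq:onept}, since $R\le t/4$. For $n=R$ and $|x|>t/2$ it is trivial, since then $\jb x\ge\sqrt R/2$.

For $n<R$, condition on $H^0$ outside $[x+1,x+R-1]$. By Lemma~\ref{lmm:exact} and FKG, $H^0(x+n)-H^0(x)$ is stochastically smaller than the same increment of a uniform bridge. The latter has mean $\frac nR(H^0(x+R)-H^0(x))$. Its centered $L^q$ norm is at most $C_q\sqrt n$, by Hoeffding's inequality for sampling without replacement. This bounds the positive part in \eqref{eq:incr}. The same argument on $[x+n-R,x+n]$ bounds the negative part.

By dyadic chaining, \eqref{eq:incr} implies that for dyadic $s\le R$ the oscillation of $H^0$ on $[is,(i+1)s]$ has $L^q$ norm at most $C_q\jb{is}\sqrt s$. So the maximum of \eqref{eq:K1} has $q$-th moment at most $C_q\sum_{s\in\{r,R\}}\sum_i\jb{is}^{-q}\le C_qR/r$. Combining the oscillation bound for $s=R$ with \eqref{eq:onept}, we see in the same way that
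\[
Z=\max_{|x|\le3t/4}\frac{|H^0(x)-t/2-x^2/(2t)|}{\sqrt R\,\jb x^{3/2}}
\]
has bounded moments of all orders. Since $\frac16x^2/R^2\le x^2/(2t\sqrt R)\le\frac12x^2/R^2$, both quantities in \eqref{eq:K2} are at most $C(1+Z)^4$ for $|x|\le3t/4$. For $|x|>3t/4$ the first one is negative, as $H^0(x)-t/2\ge|x|/3$. The second one is nonincreasing in $|x|$ beyond $t/2$, as $H^0$ has steps $\pm1$. This proves \eqref{eq:reg0}.

Now we insert the mark. By \eqref{eq:hat}, $K_r(H)\le4K_r(\hat H)$. The map $H\mapsto(\hat H,\xi)$ is a bijection onto the pairs formed by a wedge path and one of its local minima. Let $\Theta=K_r^q$ and $\varphi(j)=(2-|j|/(MR))_+$, and let $\Delta$ be the discrete Laplacian. Summation by parts in \eqref{eq:mu} gives
\begin{align*}
\E[\varphi(\xi)\Theta(\hat H)]&=\E\Big[\Theta(H^0)\,\frac12\sum_j\varphi(j)\Delta H^0(j)\Big]\\
&\quad+\E\Big[\sum_{j:\ \text{local max.\ of }H^0}\varphi(j)\big(\Theta(H^0)-\Theta(H^0-2\cdot\one_{\{j\}})\big)\Big].
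\end{align*}
In the first term, by \eqref{eq:K2},
\[
\sum_j\varphi(j)\Delta H^0(j)=\frac{H^0(2MR)+H^0(-2MR)-2H^0(0)}{MR}\le\frac{CMK_r(H^0)}{\sqrt R}.
\]
For the second term, fix an expression that attains the maximum $K_r(H^0)$. It involves at most two sites. Lowering $H^0$ at any other site cannot decrease $K_r$, and lowering it at one of these two decreases $K_r$ by at most $2/\sqrt r$. Hence the sum over $j$ is at most $C_qK_r(H^0)^{q-1}/\sqrt r$. Since $\varphi(\xi)\ge1$ when $\jb\xi\le M$, the bound \eqref{eq:reg} follows from \eqref{eq:reg0}.
\end{proof}

\subsection{Random-walk bounds on near ties}\label{ss:resample}

Let $d_-=\xi-x_-$ and $d_+=x_+-\xi+1$; both are at least $1$. A \emph{cell} is a triple $(r,J,X)$, where $r\le R$ is dyadic and $J,X$ are nonempty intervals with at most $10r$ points each. To a cell we associate
\[
M=\max_{y\in J\cup X}\jb y,\qquad\chi(X)=\sqrt R\;\P(\xi\in X),
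\]
and the two events
\[
\cT^\pm(r,J,X)=\cT\cap\{x_\pm\in J,\ \xi\in X,\ d_\pm\ge r\}.
\]
We state the estimates for $\cT^-$. They hold for $\cT^+$ with the same proofs, after exchanging left and right.

Given $N\ge1$, let $n_-=\lfloor R/(100N)^2\rfloor$ and $n_+=\lfloor r/(100N)^2\rfloor$. Let $B$ be a two-sided simple random walk. Let $\mathcal M_x$ be the event that $x$ is the leftmost minimizer of $h+B$ on $[x-n_-,x+n_+]$. With the convention $0/0=0$, set
\[
W_x=\exp\Big(\frac{|B(x-n_-)-B(x)|}{\sqrt{n_-}}+\frac{|B(x+n_+)-B(x)|}{\sqrt{n_+}}\Big),\qquad
A_{J,r,N}(h)=\sum_{x\in J}\E_B[W_x;\mathcal M_x].
\]
From now on, $\eps=1/50$.

\begin{lemma}\label{lmm:cell}
For every $q\ge0$, every cell and every $h$,
\begin{equation}\label{eq:cell}
\P\big(\cT^-(r,J,X)\big)\le\frac{C_q}R\,\frac{\Gamma(h)^q}{M^{q-3}}\Big(\frac Rr\Big)^{\frac12+2\eps}\chi(X)^{1-\eps}\sum_{k\ \mathrm{dyadic}}k^{-10}A_{J,r,2kM^2}(h).
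\end{equation}
\end{lemma}

\begin{proof}
Fix $x\in J$ and a dyadic $k$, and put $N=2kM^2$. Let
\[
F=(-\infty,x-R]\cup\{x\}\cup[x+r-1,\infty),\qquad\kappa=K_r(H;F).
\]
We estimate the probability of
\[
\cT_{x,k}=\cT^-(r,J,X)\cap\{x_-=x,\ k\le\kappa<2k\}.
\]
This event is contained in
\[
\cU=\{\xi\in X,\ \xi\ge x+r,\ |S(x)-S(x_+)|\le1,\ k\le\kappa<2k\},
\]
which is determined by $\xi$ and the restriction of $H$ to $F$. On $\cU$, by \eqref{eq:K1},
\begin{equation}\label{eq:slopes}
|H(x-R)-H(x)|\le N\sqrt R,\qquad|H(x+r-1)-H(x)|\le N\sqrt r.
\end{equation}

\smallskip
(i) \emph{Localization.} The set $F$ contains a site $o$ with $|o|\le R$, namely $0$ or $x$. On $\cT_{x,k}$ it also contains $x_-$ and $x_+$, and $S(x_\pm)\le S(o)+1$. By \eqref{eq:K2},
\[
H(x_\pm)-H(o)\ge\sqrt R\,\big(\psi(x_\pm)-2\kappa-4\big).
\]
So \eqref{eq:Gamma} shows that either $|x_\pm|<\Gamma(h)R$ or $\psi(x_\pm)\le4\kappa+10$. Since $\xi$ lies between $x_-$ and $x_+$, we conclude that
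\begin{equation}\label{eq:loc}
\cT_{x,k}\text{ is empty unless }M\le Ck\Gamma(h).
\end{equation}

\smallskip
(ii) \emph{Resampling off $F$.} Condition on values of $\xi$ and $H|_F$ for which $\cU$ occurs. The rest of $H$ is a pair of bridges, with $R$ and $r-1$ steps, which we read outward from $x$. By Lemma~\ref{lmm:exact}, their law is the uniform one reweighted by a nonincreasing function. The event that $x$ is the leftmost minimizer of $h+H$ on $[x-n_-,x+n_+]$ is increasing, and it is implied by $x_-=x$. By FKG, its probability is at most its probability for two independent uniform bridges.

Consider one of these bridges, and suppose that the corresponding $n\in\{n_-,n_+\}$ is positive. Then $n$ is at most half of its length. By \eqref{eq:slopes}, its mean step $\theta$ satisfies $|\theta|\le\min\{1/50,n^{-1/2}\}$. By Stirling's formula, the law of its first $n$ steps has density at most $C$ with respect to independent signs of mean $\theta$. The latter law has density $\prod_i(1+\theta\varsigma_i)\le\exp(|\sum_i\varsigma_i|/\sqrt n)$ with respect to symmetric signs $\varsigma_1,\dots,\varsigma_n$. Therefore
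\begin{equation}\label{eq:arms}
\P(\cT_{x,k})\le C\,\E_B[W_x;\mathcal M_x]\;\P(\cU).
\end{equation}

\smallskip
(iii) \emph{Resampling $H(x)$.} We claim that
\begin{equation}\label{eq:anti}
\P(\cU)\le\frac{CN}{\sqrt r}\,\P\big(\xi\in X,\ K_r(H)\ge k/3\big).
\end{equation}
This is trivial if $100N>\sqrt r$, so assume the opposite. Condition on $\xi\in X\cap[x+r,\infty)$ and on the restriction of $H$ to $F\setminus\{x\}$. This fixes $S(x_+)$, so at most two values of $H(x)$ produce $\cU$. Let $y$ be such a value.

The conditional probability of $\{H(x)=y\}$ is proportional to the number of pairs of bridges issuing from height $y$, times the average of $\mu_t$ over these pairs. Lower the starting height by $2$ and, in each bridge, turn a uniformly chosen down-step into an up-step. This maps a uniform pair of bridges to a uniform pair that lies below it. Hence the average of $\mu_t$ does not decrease when $y$ is replaced by $y-2$.

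Under the same replacement, the number of bridges with $n$ steps and total increment $d$ is multiplied by $(n-d)/(n+d+2)$. By \eqref{eq:slopes}, this factor is at least $1-9N/\sqrt r$ for both bridges in each of the first $\sqrt r/N$ replacements. Thus each of the values $y-2i$, $0\le i\le\sqrt r/N$, is at least $c$ times as likely as $y$. At each of them $\kappa$ has changed by at most $2$, so $K_r(H)\ge\max\{1,k-2\}\ge k/3$. Summing over $i$ proves \eqref{eq:anti}.

\smallskip
By Lemma~\ref{lmm:reg} with exponent $(q+11)/\eps$ and the Markov inequality,
\begin{align*}
\P\big(\xi\in X,\ K_r(H)\ge k/3\big)&\le\P(\xi\in X)^{1-\eps}\,\P\big(\jb\xi\le M,\ K_r(H)\ge k/3\big)^\eps\\
&\le C_qR^{-1/2}\chi(X)^{1-\eps}M(R/r)^{2\eps}k^{-q-11}.
\end{align*}
Insert this into \eqref{eq:anti} and \eqref{eq:arms}. By \eqref{eq:loc}, we may multiply the resulting bound by $(Ck\Gamma(h)/M)^q$. Summing over $x$ and $k$ gives \eqref{eq:cell}.
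\end{proof}

\subsection{Estimates for the random walks}\label{ss:rw}

We need a version of Proposition~\ref{prp:known}(iii) that is uniform in the starting point and allows exponential weights. For three walks and an interval, the \emph{total oscillation} is the sum of the three oscillations on that interval.

\begin{lemma}\label{lmm:cone}
Let $\Omega$ be the total oscillation of $B_0,B_1,B_2$ on $[0,2n]$, divided by $\sqrt n$. For all $\lambda,s\ge0$ and integers $n\ge0$,
\[
\E[e^{\lambda\Omega};\tau_s>n]\le C_\lambda(1+s)^{3/2}(1+n)^{-3/4}.
\]
\end{lemma}

\begin{proof}
Let $l=\lceil s^2\rceil+1$. With probability at least $c$, both $B_0+B_1$ and $B_0+B_2$ are at least $s$ at time $l$. This event and $\{\tau_0>l\}$ are increasing in the steps. The Harris inequality and the Markov property give
\[
c\,\P(\tau_0>l)\,\P(\tau_s>n)\le\P(\tau_0>l+n).
\]
By Proposition~\ref{prp:known}(iii), this proves the case $\lambda=0$.

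For general $\lambda$ and $n\ge1$, let $n_i=\lfloor2^{1-i}n\rfloor$ for $i\ge0$. Let $\Omega_i$ be the total oscillation on $[n_{i+1},n_i]$, divided by $\sqrt n$. The numbers $\theta_i=2^{-i/4}/10$ have sum less than $1$. Thus $\Omega\le\max_i\Omega_i/\theta_i$, and
\[
e^{\lambda\Omega}\le e^\lambda+\sum_ie^{\lambda\Omega_i/\theta_i}\one\{\Omega_i>\theta_i\}.
\]
Since $\P(\Omega_i>y)\le C\exp(-c2^iy^2)$, the $i$-th term has mean at most $C_\lambda\exp(-c2^{i/2})$. It is independent of the event $\{\tau_s>n_{i+1}\}$, which contains $\{\tau_s>n\}$ and has probability at most $C2^{3i/4}(1+s)^{3/2}n^{-3/4}$. The sum over $i$ converges.
\end{proof}

\begin{lemma}\label{lmm:A}
Let $|J|\le10r$ and $N\ge1$. For every $h$,
\begin{equation}\label{eq:Asup}
A_{J,r,N}(h)\le CN^2.
\end{equation}
If $h$ is the height function of a configuration with law $\nu$, then $\Gamma(h)$ has bounded moments of all orders, and for every $q\ge0$,
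\begin{equation}\label{eq:AL2}
\big\|\Gamma^qA_{J,r,N}\big\|\le C_qN^4\Big(\frac{|J|}R\Big)^{3/8}\Big(\frac{|J|}r\Big)^{3/8}.
\end{equation}
\end{lemma}

\begin{proof}
Divide $J$ into at most $CN^2$ intervals $J'=[c_1,c_2]$ with $c_2-c_1\le n_+/2$. Since $n_+\le n_-$, the events $\mathcal M_x$, $x\in J'$, are disjoint. Hence
\begin{equation}\label{eq:Aunion}
A_{J',r,N}(h)\le\E_B\Big[\max_{x\in J'}W_x;\ \bigcup_{x\in J'}\mathcal M_x\Big].
\end{equation}
The expectation of $\max_{x\in J'}W_x$ is bounded, by the maximal inequality for $B$. This proves \eqref{eq:Asup}.

Next let
\[
\|h\|_*=\sup_{x\in\Z,\ |o|\le R}\frac{|h(x)-h(o)|}{\sqrt R\,\jb x^{3/4}}.
\]
Then $\Gamma(h)\le C(1+\|h\|_*)^4$. By Doob's inequality on the ranges $|x|\le2^iR$, the seminorm $\|h\|_*$ has bounded moments under $\nu$. This remains true, with the same bounds, if any fixed set of steps of $h$ is replaced by zeros.

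To square \eqref{eq:Aunion}, take an independent copy $B'$ of $B$. Let $l_\pm=\lceil n_\pm/2\rceil$. Let $O_-,O_0,O_+$ be the total oscillations of $h,B,B'$ on the intervals
\[
[c_1-2l_-,c_1],\qquad J',\qquad[c_2,c_2+2l_+],
\]
and set $\Omega_*=O_-/\sqrt{l_-}+O_0/\sqrt{|J'|}+O_+/\sqrt{l_+}$. For $x\in J'$, the weights $W_x$ of $B$ and of $B'$ are at most $e^{2\Omega_*}$. Let $h^\circ$ be $h$ with its steps in the three intervals replaced by zeros. Then $\|h\|_*\le\|h^\circ\|_*+\Omega_*$, and $h^\circ$ is independent of those steps.

Suppose that the union in \eqref{eq:Aunion} occurs for both $B$ and $B'$. Then neither $h+B$ nor $h+B'$ falls more than $O_0$ below its value at $c_2$ during the $l_+$ steps to the right of $c_2$. The same is true at $c_1$ for the $l_-$ steps to its left. Given the steps in $J'$, the two sides are independent, and Lemma~\ref{lmm:cone} applies to each with $s=O_0$. We obtain
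\[
\big\|\Gamma^qA_{J',r,N}\big\|^2\le C_q\,\frac{\E\big[(1+O_0)^3e^{C_qO_0/\sqrt{|J'|}}\big]}{(1+l_-)^{3/4}(1+l_+)^{3/4}}\le C_q\,\frac{N^3|J'|^{3/2}}{(Rr)^{3/4}}.
\]
Taking square roots and summing over the intervals $J'$ proves \eqref{eq:AL2}.
\end{proof}

\subsection{Summation over the cells}\label{ss:end}

First we cover the event $\cT\cap\{x_-<a\le x_+\}$ by events $\cT^\pm(r,J,X)$. On this event, choose the sign for which $d_\pm$ is larger, and call this larger value $d$. Let $r$ be the largest dyadic number not exceeding $d\wedge R$.

If $r<R$, then $x_+-x_-<4r$, and we use the single cell with $J=X=[a-4r,a+4r]$. It has $M\ge\jb a$. If $r=R$, we take $J$ and $X$ among the blocks $[iR,(i+1)R-1]$, $i\in\Z$. Since $|a-\xi|\le d$, only pairs of blocks with $M\ge c\jb a$ are needed. At most $Cs^2$ pairs have $M\le s$.

Call the resulting family of cells $\mathcal F_a$. For each dyadic $r\le R$,
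\begin{equation}\label{eq:sumM}
\sum_{J,X:\ (r,J,X)\in\mathcal F_a}M^{-5}\le C\jb a^{-3}.
\end{equation}

It remains to bound the factor $\chi(X)$ in \eqref{eq:cell} for short intervals $X$. We get this from Lemma~\ref{lmm:cell} itself, by a bootstrap in $t$.

\begin{lemma}\label{lmm:local}
For all $j,a\in\Z$ and all $h$,
\begin{align}
\P(\xi=j)&\le CR^{-3/2}\jb j^{56},\label{eq:xilocal}\\
\P(\cT,\ x_-<a\le x_+)&\le CR^{-1}\Gamma(h)^{55}\jb a^{-3}.\label{eq:quenched}
\end{align}
\end{lemma}

\begin{proof}
Let $\Lambda_t=1\vee\sup_jR^{3/2}\jb j^{-56}\P(\xi_t=j)$, which is at most $R^{3/2}$. For any cell, $\chi(X)\le CM$ by Lemma~\ref{lmm:reg} with $r=R$, and $\chi(X)\le C\Lambda_tM^{56}r/R$ by the definition of $\Lambda_t$. Therefore
\[
\chi(X)^{1-\eps}\le CM^{43}\Lambda_t^{3/4}(r/R)^{3/4}.
\]
By \eqref{eq:cell} with $q=55$ and \eqref{eq:Asup},
\[
\P\big(\cT^\pm(r,J,X)\big)\le CR^{-1}\Lambda_t^{3/4}\,\Gamma(h)^{55}M^{-5}(r/R)^{\frac14-2\eps}.
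\]
Summing over $\mathcal F_a$ with \eqref{eq:sumM} gives
\begin{equation}\label{eq:boot}
\P(\cT,\ x_-<a\le x_+)\le CR^{-1}\Lambda_t^{3/4}\,\Gamma(h)^{55}\jb a^{-3}.
\end{equation}
So both claims follow once we show that $\Lambda_t$ is bounded.

Run the system with the second-class particle up to time $t$, and let $(H',\xi')$ be its marked path and mark. Let $\eta$ be its configuration as seen from the site $j$, with the second-class particle counted as a particle. By the Markov property,
\[
\P(\xi_{2t}=j)=\E\big[D_{\xi'-j}\phi_t(\eta)\big].
\]
The configuration $\eta$ has a height function $h$ with $|h-H'(\cdot+j)|\le\frac12$. By \eqref{eq:K2}, for $|o|\le R$ and all $x$,
\[
h(o)-h(x)\le\sqrt R\,\big(4\jb j^2+2K_R(H')+1\big).
\]
If $\jb j\le\sqrt R$, this and the definition of $\psi$ imply $\Gamma(h)\le C\jb jK_R(H')$. Splitting into dyadic ranges of $\jb{\xi'-j}$ and using Lemma~\ref{lmm:reg}, we also have
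\[
\E\big[K_R(H')^{55}\jb{\xi'-j}^{-3}\big]\le C\sum_{s\ \mathrm{dyadic}}s^{-3}(s+\jb j)R^{-1/2}\le C\jb jR^{-1/2}.
\]
Hence \eqref{eq:tie1} and \eqref{eq:boot} yield
\[
\P(\xi_{2t}=j)\le C\Lambda_t^{3/4}R^{-3/2}\jb j^{56}.
\]
For $\jb j>\sqrt R$ this bound is trivial. Since $R(2t)$ is $R(t)$ or $2R(t)$, we have proved that $\Lambda_{2t}\le C\Lambda_t^{3/4}$ for all $t\ge64$. As $\Lambda_t\le128$ for $64\le t\le128$, it follows that $\sup_{t\ge64}\Lambda_t<\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:key}]
The function $D_a\phi_t$ does not depend on $\eta(a)$, so we may restrict to $\eta(a)=1$. Then \eqref{eq:key1} follows from \eqref{eq:tie1}, \eqref{eq:quenched} and the moment bound on $\Gamma$.

For \eqref{eq:key2}, let $b=a+z$ and $I=[a,b-1]$. By exchangeability we may restrict to $\eta(a)=1$ and $\eta(b)=0$. It then suffices to bound the $L^2(\nu)$ norm of the right side of \eqref{eq:tie2}. By \eqref{eq:xilocal}, $\chi(X)\le CM^{56}|X|/R$. Hence \eqref{eq:cell} with $q=72$ and \eqref{eq:AL2} give, for every cell,
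\begin{equation}\label{eq:final}
\big\|\P\big(\cT^\pm(r,J,X)\big)\big\|\le\frac C{RM^5}\Big(\frac Rr\Big)^{\frac78+2\eps}\Big(\frac{|X|}R\Big)^{1-\eps}\Big(\frac{|J|}R\Big)^{3/4}.
\end{equation}
On the event in \eqref{eq:tie2}, exactly one of $x_\pm$ lies in $I$. Let $d$ be the corresponding one of $d_\pm$. We split the event into two parts.

\smallskip
(i) Suppose that $d\ge z$. Let $r$ be the largest dyadic number not exceeding $d\wedge R$, so that $r>z/2$. We use cells with $J=I$. For $r<R$ we take $X=[a-2r,b+2r]$, and for $r=R$ we let $X$ run over all blocks. These cells have $M\ge\jb a$ and satisfy the bound \eqref{eq:sumM}. By \eqref{eq:final}, this part contributes at most
\[
\frac CR\,\jb a^{-3}\Big(\frac zR\Big)^{3/4}\sum_{r\le R\ \mathrm{dyadic}}\Big(\frac rR\Big)^{\frac18-3\eps}.
\]

\smallskip
(ii) Suppose that $d<z$. Then $\xi\in[a-z,b+z]$, and either $x_-<a\le x_+$ or $x_-<b\le x_+$. We use the cells of $\mathcal F_a\cup\mathcal F_b$, with each $X$ intersected with $[a-z,b+z]$ and empty intersections discarded. These cells have $|X|\le C(r\wedge z)$, $|J|\le10r$ and $M\ge c\jb a$, and they again satisfy the bound \eqref{eq:sumM}. By \eqref{eq:final}, this part contributes at most
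\[
\frac CR\,\jb a^{-3}\sum_{r\le R\ \mathrm{dyadic}}\Big(\frac Rr\Big)^{\frac18+2\eps}\Big(\frac{r\wedge z}R\Big)^{1-\eps}\le\frac CR\,\jb a^{-3}\Big(\frac zR\Big)^{\frac78-3\eps}.
\]

\smallskip
Since $3\eps<1/8$, both contributions are at most $CR^{-1}(z/R)^{3/4}\jb a^{-3}$. This proves \eqref{eq:key2}, and with it Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} M. Bal\'azs and T. Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple exclusion process. \emph{Ann. of Math.} \textbf{171} (2010), 1237--1265.

\bibitem{BKS} H. van Beijeren, R. Kutner and H. Spohn. Excess noise for driven diffusive systems. \emph{Phys. Rev. Lett.} \textbf{54} (1985), 2026--2029.

\bibitem{B} C. Bernardin. Fluctuations in the occupation time of a site in the asymmetric simple exclusion process. \emph{Ann. Probab.} \textbf{32} (2004), 855--879.

\bibitem{BGS} C. Bernardin, P. Gon\c calves and S. Sethuraman. Occupation times of long-range exclusion and connections to KPZ class exponents. \emph{Probab. Theory Related Fields} \textbf{166} (2016), 365--428. Numbering as in arXiv:1407.7888.

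\bibitem{CD} I. Corwin and E. Dimitrov. Transversal fluctuations of the ASEP, stochastic six vertex model, and Hall--Littlewood Gibbsian line ensembles. \emph{Comm. Math. Phys.} \textbf{363} (2018), 435--501.

\bibitem{CH} I. Corwin and A. Hammond. Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} \textbf{195} (2014), 441--508.

\bibitem{DW} D. Denisov and V. Wachtel. Random walks in cones. \emph{Ann. Probab.} \textbf{43} (2015), 992--1044.

\bibitem{DJLS} B. Derrida, S. A. Janowsky, J. L. Lebowitz and E. R. Speer. Exact solution of the totally asymmetric simple exclusion process: shock profiles. \emph{J. Stat. Phys.} \textbf{73} (1993), 813--842.

\bibitem{FS} P. L. Ferrari and H. Spohn. Scaling limit for the space-time covariance of the stationary totally asymmetric simple exclusion process. \emph{Comm. Math. Phys.} \textbf{265} (2006), 1--44.

\bibitem{FKG} C. M. Fortuin, P. W. Kasteleyn and J. Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm. Math. Phys.} \textbf{22} (1971), 89--103.

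\bibitem{GYZ} C. Gu, L. Yang and L. Zhao. Scaling limit of additive functionals for reversible non-gradient exclusion process: critical cases. arXiv:2606.13442 (2026).

\bibitem{J} K. Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} \textbf{209} (2000), 437--476.

\bibitem{LR} M. Ledoux and B. Rider. Small deviations for beta ensembles. \emph{Electron. J. Probab.} \textbf{15} (2010), 1319--1343.

\bibitem{L} T. M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{QV} J. Quastel and B. Valk\'o. $t^{1/3}$ superdiffusivity of finite-range asymmetric exclusion processes on $\Z$. \emph{Comm. Math. Phys.} \textbf{273} (2007), 379--394.

\bibitem{Se} T. Sepp\"al\"ainen. Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process. \emph{Ann. Probab.} \textbf{27} (1999), 361--415.

\bibitem{S} S. Sethuraman. An equivalence of $H_{-1}$ norms for the simple exclusion process. \emph{Ann. Probab.} \textbf{31} (2003), 35--62.

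\bibitem{V} S. R. S. Varadhan. Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{31} (1995), 273--285.

\end{thebibliography}
\end{document}
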